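\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\one}{{\mathbf 1}}

\begin{document}

\title[Absolute continuity of the non-critical IDS]{Absolute continuity of the non-critical integrated density of states for all irrational frequencies}
\author{Claude}
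\date{Autonomous unpublished manuscript}

\begin{abstract}
For every analytic potential and every irrational frequency, the integrated density of states of a one-frequency Schr\"odinger operator is shown to be absolutely continuous wherever the Lyapunov exponent is positive. Its singular part is therefore exactly its part on the critical energies. The method also applies to Diophantine multi-frequency shifts and to the skew-shift.
\end{abstract}

\maketitle

\section{Introduction}
Let $\T=\R/\Z$, $V\in C^\omega(\T,\R)$ and $\alpha\in\R\setminus\Q$. We study the operators
\begin{equation}\label{sch}
(H_xu)_n=u_{n+1}+u_{n-1}+V(x+n\alpha)u_n,\qquad x\in\T,
\end{equation}
on $\ell^2(\Z)$. Their density of states measure $\nu$ and integrated density of states (IDS) $N$ are
$$
\nu(B)=\int_\T\langle e_0,\one_B(H_x)e_0\rangle\,dx,\qquad N(E)=\nu((-\infty,E]),
$$
where $e_0$ is the unit vector at the origin.

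Write $L(E,\epsilon)$ for the Lyapunov exponent at the complex phase $x+i\epsilon$, and $L(E)=L(E,0)$. The \emph{acceleration} $\omega(E)=\frac1{2\pi}\partial_\epsilon^+L(E,0)$ is an integer \cite{avila}. In Avila's global theory an energy in the spectrum is called
\begin{enumerate}
\item \emph{subcritical} if $L(E)=0$ and $\omega(E)=0$;
\item \emph{critical} if $L(E)=0$ and $\omega(E)>0$;
\item \emph{supercritical} if $L(E)>0$.
\end{enumerate}

For the almost Mathieu operator, $V=2\lambda\cos2\pi x$, the IDS is absolutely continuous exactly when $|\lambda|\ne1$, whatever the irrational frequency. This was completed by Avila and Damanik \cite{ad}, the Diophantine case going back to \cite{J}. It is natural to ask whether criticality is the only obstruction for general $V$. At subcritical energies absolute continuity follows from Avila's almost reducibility theorem \cite{avila1,avila2}.

At supercritical energies the known results restrict the frequency or the potential. Goldstein and Schlag \cite{gs2} treated general $V$ for almost every $\alpha$, with an implicit exceptional set. Ge, Jitomirskaya and Zhao \cite{gjz} treated every strongly Diophantine $\alpha$, for small perturbations of the non-critical almost Mathieu operator and, more generally, of non-critical operators with $\omega\le1$. Ge and Jitomirskaya \cite{gj} extended this to all irrational $\alpha$ for non-critical Type I operators; at supercritical energies, Type I means $\omega=1$. Large trigonometric polynomials with Diophantine $\alpha$ are covered in \cite{wxyz}; see also \cite{lwyz} for related work based on duality. For arbitrary acceleration, Cantor spectrum in the supercritical regime was obtained recently in \cite{gjy}, and by another method for Diophantine $\alpha$ in \cite{hsy}.

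Our main result has no condition on the arithmetic of $\alpha$, on the acceleration, or on the size of $V$.

\begin{Theorem}\label{main}
Let $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$. Then $\nu$ is absolutely continuous on $\{E:L(E)>0\}$.
\end{Theorem}

Together with what is known when $L=0$, this determines the Lebesgue decomposition of $\nu$.

\begin{Theorem}\label{full}
Let $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$. The singular part of $\nu$ is the restriction of $\nu$ to the set of critical energies. In particular, the IDS is absolutely continuous if and only if this set has $\nu$-measure zero.
\end{Theorem}

\begin{Remark}
The operators for which absolute continuity is proved in \cite{gjz,gj} have no critical energies. By \cite{avila}, for each irrational $\alpha$ the same is true of a typical (prevalent) analytic $V$.
\end{Remark}

\begin{Remark}
Theorem \ref{main} uses neither duality nor almost reducibility. The preprints \cite{avila1,avila2} enter only through the subcritical part of Theorem \ref{full}.
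\end{Remark}

The Lyapunov exponent is absolutely continuous as well, but here some arithmetic condition is necessary. Let $p_n/q_n$ be the continued fraction convergents of $\alpha$, and $\beta(\alpha)=\limsup q_n^{-1}\ln q_{n+1}$.

\begin{Theorem}\label{lyap}
{\rm(1)} For $V\in C^\omega(\T,\R)$ there is $C_V>0$ such that, for all $\alpha\in\R\setminus\Q$, the function $L$ is locally absolutely continuous on $\{E:L(E)>C_V\beta(\alpha)\}$.

{\rm(2)} If $V=2\lambda\cos2\pi x$ with $\lambda>1$, then for a dense $G_\delta$ set of $\alpha$ the function $L$ has infinite variation on $[-2\lambda-2,2\lambda+2]$.
\end{Theorem}

The method is not limited to one frequency. In the next theorem $V(x+n\alpha)$ in \eqref{sch} is replaced by $V(T^nx)$, with $x\in\T^d$ and $V\in C^\omega(\T^d,\R)$.

\begin{Theorem}\label{multi}
Both $N$ and $L$ are locally absolutely continuous
\begin{enumerate}
\item on $\{E:L(E)>0\}$, if $Tx=x+\alpha$ and $\dist(k\cdot\alpha,\Z)\ge c|k|^{-\tau}$ for some $c,\tau>0$ and all $k\in\Z^d\setminus\{0\}$;
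\item on $\R$, if $T(x_1,x_2)=(x_1+x_2,x_2+\alpha)$ and $V=\lambda v$ with $v$ analytic and nonconstant, for almost every $\alpha$ and all $\lambda\ge\lambda_0(v,\alpha)$.
\end{enumerate}
\end{Theorem}

\begin{Remark}
We do not know whether, for $d\ge2$, the statement about $N$ in (1) holds for all rationally independent $\alpha$.
\end{Remark}

We close with the ideas of the proof. As in \cite{gjz}, we pass from regularity of $L$ to that of $N$ through the boundary behavior of the Borel transform of $\nu$. The regularity we use is bounded variation, which suffices by the F. and M. Riesz theorem and requires no homogeneity of the spectrum. The avalanche principle \cite{gs1} approximates $L$ within $e^{-cq_n}$ by a finite scale expression $F_n$. We observe that $F_n$ is essentially a piecewise polynomial of complexity $q_n^C$. Hence $F_{n+1}-F_n$ has variation at most $q_{n+1}^Ce^{-cq_n}$, which settles the case $\beta(\alpha)=0$.

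By Theorem \ref{lyap}(2), this argument cannot work for all $\alpha$. When $q_{n+1}$ is exponentially large in $q_n$, we show that the variation of $F_{n+1}-F_n$ is concentrated on a few intervals of small $\nu$-measure. A variant of the Riesz theorem allows us to discard them. These intervals surround the energies where an eigenvalue of the periodic approximant has small slope in $x$. Removing energies of small slope goes back to \cite{gs2}, and is combined with H\"older continuity of the IDS in \cite{hsy}. Periodic approximation was used for Liouville frequencies in \cite{ad}.

\section{Preliminaries}

\subsection{Schr\"odinger cocycles and the Lyapunov exponent}
Fix $h\in(0,1)$ such that $V$ is holomorphic and bounded for $|\Im x|<2h$. For $2\times2$ matrices, $\|\cdot\|$ is the \emph{Hilbert--Schmidt} norm. Put
$$
S(w)=\begin{pmatrix}w&-1\\1&0\end{pmatrix},\qquad A_m(x,z)=S(z-V(x+(m-1)\alpha))\cdots S(z-V(x)),
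$$
$$
L_m(z,\epsilon)=\frac1m\int_\T\ln\|A_m(x+i\epsilon,z)\|\,dx,\qquad L(z,\epsilon)=\lim_m L_m(z,\epsilon)=\inf_mL_m(z,\epsilon).
$$
We omit $\epsilon$ when it is zero. The measure $\nu$ has no atoms, and the Thouless formula reads $L(E)=\int\ln|E-t|\,d\nu(t)$. In particular $L$ is analytic off the spectrum, so we may keep all energies in a disc depending only on $V$. Unless stated otherwise, constants $C,c>0$ depend only on $V$. For $|\epsilon|\le h$, the functions $L_m$ and $L$ are convex in $\epsilon$ with values in $[0,C]$. They are thus $C$-Lipschitz in $\epsilon$ for $|\epsilon|\le h/2$.

\begin{Theorem}[\cite{bj}]\label{cont}
As a function of $(\alpha,E)\in\R^2$, $L$ is continuous at every point with $\alpha\notin\Q$.
\end{Theorem}

\begin{Lemma}\label{upper}
Let $I$ be a compact interval and $\xi>0$. There is $r>0$ such that for all large $m$, all $E\in I$, $x\in\T$, and all $w_j\in\C$ with $|w_j-E+V(x+j\alpha)|\le r$,
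$$
\|S(w_{m-1})\cdots S(w_0)\|\le e^{m(L(E)+\xi)}.
$$
\end{Lemma}
\begin{proof}
By unique ergodicity \cite{furman}, for each $E$ there is $m_0$ with $\sup_x\ln\|A_{m_0}(x,E)\|<m_0(L(E)+\xi/2)$. By Theorem \ref{cont}, this inequality survives small changes of $E$ and of the factors. Use compactness of $I$ and split the product into blocks of length $m_0$.
\end{proof}

We also need two standard facts on uniform hyperbolicity. First, if $H_{x+i\epsilon}u=zu$ has no nonzero bounded solution for any $x\in\T$, then the cocycle with parameters $(z,\epsilon)$ is uniformly hyperbolic (see \cite{dfly}). Second, uniform hyperbolicity is an open condition, under which the Lyapunov exponent is pluriharmonic in holomorphic parameters (see \cite{avila}). So near such parameters $L(z,\epsilon)$ is harmonic in $z$ and affine in $\epsilon$.

\subsection{The avalanche principle}
The following is a form of the principle of Goldstein and Schlag \cite{gs1} with no restriction on the number of factors; compare \cite{dk}.

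\begin{Lemma}\label{AP}
Let $\Lambda$ be large, $k\ge3$, and let $B_1,\dots,B_k\in{\rm SL}(2,\C)$ satisfy $0.9\Lambda\le\ln\|B_j\|\le1.1\Lambda$ and $\ln\|B_{j+1}B_j\|\ge1.8\Lambda$ for all $j$. Then
$$
\Big|\ln\|B_k\cdots B_1\|+\sum_{j=2}^{k-1}\ln\|B_j\|-\sum_{j=1}^{k-1}\ln\|B_{j+1}B_j\|\Big|\le Cke^{-\Lambda}.
$$
\end{Lemma}
\begin{proof}
By singular value decomposition, the product equals $M=D_kR_{k-1}\cdots R_1D_1$ up to unitary factors. Here $R_j$ is unitary, $D_j={\rm diag}(\mu_j,\mu_j^{-1})$, and $\ln\mu_j=\ln\|B_j\|+O(e^{-\Lambda})$. Let $r_j=|(R_j)_{11}|$. Then $\|B_{j+1}B_j\|/(\mu_j\mu_{j+1})=r_j+O(e^{-1.8\Lambda})$, so $r_j\ge\frac12e^{-0.4\Lambda}$.

It follows that $D_{j+1}R_j$ preserves the cone $|v_2|\le16e^{-1.4\Lambda}|v_1|$, and in this cone multiplies $|v_1|$ by $\mu_{j+1}r_j(1+O(e^{-\Lambda}))$. Hence $\ln|M_{11}|=\sum\ln\mu_j+\sum\ln r_j+O(ke^{-\Lambda})$ and $|M_{21}|\le e^{-\Lambda}|M_{11}|$. Transposing gives $|M_{12}|\le e^{-\Lambda}|M_{11}|$. Since $|\det M|=1$ and $|M_{11}|\ge\mu_1$, we get $\|M\|=|M_{11}|(1+O(e^{-\Lambda}))$.
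\end{proof}

\subsection{Borel transforms}
For a finite complex measure $\mu$ on $\R$, let $G_\mu(z)=\int(t-z)^{-1}d\mu(t)$, and let $\mu_s$ be the singular part of $\mu$. If $\mu\ge0$, then for $\mu_s$-a.e.\ $E$
\begin{equation}\label{blow}
\Im G_\mu(E+iy)\ge\frac{\mu([E-y,E+y])}{2y}\longrightarrow\infty\qquad(y\downarrow0).
\end{equation}

\begin{Theorem}[Poltoratski \cite{pol}; see also \cite{jl}]\label{polt}
If $\mu\ge0$ is finite and $f\in L^1(\mu)$, then $G_{f\mu}(E+iy)/G_\mu(E+iy)\to f(E)$ as $y\downarrow0$, for $\mu_s$-a.e.\ $E$.
\end{Theorem}

Let $\mu$ be a finite real measure. Applying the theorem to the densities of $\mu$ and $\nu$ with respect to $|\mu|+\nu$, we obtain
\begin{equation}\label{real}
\lim_{y\downarrow0}\frac{G_\mu(E+iy)}{G_\nu(E+iy)}\ \text{ exists and is real for $\nu_s$-a.e. }E.
\end{equation}

\section{Proof for the supercritical case}\label{super}
We write $\Var(f;J)$ for the variation of $f$ on an interval $J$. For a finite union of intervals, we add the variations on the components. The proof rests on three statements. The first holds for any compactly supported non-atomic probability measure $\nu$ with logarithmic potential $L$.

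\begin{Theorem}\label{crit}
Let $I$ be a compact interval.

{\rm(1)} If $L$ is continuous and of bounded variation on $I$, then $L$ and $N$ are absolutely continuous in the interior of $I$.

{\rm(2)} Suppose that $L=\sum_nf_n$ on $I$, with each $f_n$ real and of bounded variation. Let $\cB_n\subset I$ be a union of $M_n\ge0$ disjoint closed intervals, and assume
$$
\sum_n\Big(\Var(f_n;I\setminus\cB_n)+\nu(\cB_n)+(M_n+1)\sup_I|f_n|^{1/2}\Big)<\infty.
$$
Then $\nu$ is absolutely continuous in the interior of $I$.
\end{Theorem}

Now fix $\alpha\notin\Q$ and a compact interval $I$ with $\gamma:=\min_IL>0$. For a large constant $C_0=C_0(V)$, put
$$
a=\gamma/C_0<1,\qquad m_n=\lceil1/a\rceil q_n,\qquad F_n=2L_{2m_n}-L_{m_n}.
$$
Each $F_n$ is smooth on $\R$.

\begin{Theorem}\label{approx}
If $C_0$ is large enough, then for all large $n$,
\begin{gather}
\sup_I|L-F_n|\le e^{-aq_n},\label{rate}\\
\Var(F_{n+1}-F_n;I)\le q_{n+1}^{23}e^{-aq_n}.\label{var}
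\end{gather}
\end{Theorem}

\begin{Theorem}\label{liou}
Fix a sufficiently small $\kappa>0$. For every large $n$ with $q_{n+1}\ge e^{44\kappa q_n}$, there is a union $\cB_n\subset I$ of at most $Cq_n^3$ closed intervals such that
$$
\nu(\cB_n)+\Var(F_{n+1}-F_n;I\setminus\cB_n)\le q_n^{-1}.
$$
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{main} and Theorem \ref{lyap}(1)]
Take $\kappa\le a/2000$ as in Theorem \ref{liou}, and $n_0$ large. On $I$ we have $L=F_{n_0}+\sum_{n\ge n_0}(F_{n+1}-F_n)$, and the $n$-th term is bounded by $2e^{-aq_n}$. If $q_{n+1}<e^{44\kappa q_n}$, set $\cB_n=\emptyset$; then \eqref{var} bounds the variation by $e^{-aq_n/3}$. Otherwise take $\cB_n$ from Theorem \ref{liou}. Since $\sum q_n^{-1}<\infty$, Theorem \ref{crit}(2) applies. The open set $\{L>0\}$ is a countable union of interiors of such intervals $I$, so Theorem \ref{main} follows.

If $\gamma>23C_0\beta(\alpha)$, the right side of \eqref{var} is summable. Theorem \ref{crit}(1) then gives Theorem \ref{lyap}(1) with $C_V=23C_0$.
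\end{proof}

Theorems \ref{crit} and \ref{approx} are proved in the rest of this section, and Theorem \ref{liou} in Section \ref{sliou}.

\subsection{Proof of Theorem \ref{crit}}
For $\Im z>0$ let $\cK f(z)=\int_\R f(t)(t-z)^{-2}dt$. If $f$ has compact support and bounded variation, then $\cK f=G_{df}$. Integration by parts gives $\int_\R\ln|t-s|\,(t-z)^{-2}dt=i\pi/(z-s)$ for real $s$. Thus $\cK L=-i\pi G_\nu$, and for $E$ in the interior of $I$,
\begin{equation}\label{hilb}
\cK(L\one_I)(E+iy)=-i\pi G_\nu(E+iy)+O(1)\qquad(y\downarrow0).
\end{equation}

(1) This is a local form of the F. and M. Riesz theorem. Let $\mu=d(L\one_I)+i\pi\nu$. By \eqref{hilb} and \eqref{blow}, $G_\mu/G_{|\mu|}\to0$ at $|\mu|_s$-a.e.\ interior point of $I$. By Theorem \ref{polt}, this limit has modulus one $|\mu|_s$-a.e. So $\mu$ is absolutely continuous in the interior of $I$, and so are its real and imaginary parts.

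(2) Put $c_n=\sup_I|f_n|^{1/2}$ and $b_k=\sum_{n\ge k}f_n\one_{\cB_n}$. We have
$$
\Var(f_n\one_{I\setminus\cB_n};\R)\le\Var(f_n;I\setminus\cB_n)+2(M_n+1)c_n^2,
$$
so $L\one_I-b_k$ is a real function of bounded variation for every $k$. By \eqref{blow}, \eqref{real} and \eqref{hilb}, for $\nu_s$-a.e.\ interior point $E$ of $I$,
\begin{equation}\label{big}
\liminf_{y\downarrow0}\Big|\frac{\cK b_k(E+iy)}{G_\nu(E+iy)}\Big|\ge\pi\qquad\text{for all }k.
\end{equation}

Let $J=[s,s']$ be a component of $\cB_n$. The set of $E>s'$ with $\nu([s',E])<c_n$ has $\nu$-measure at most $c_n$, and similarly to the left of $J$. Since $\sum(\nu(\cB_n)+2M_nc_n)<\infty$, the Borel--Cantelli lemma shows that for $\nu$-a.e.\ $E$, all large $n$, and all components $J$ of $\cB_n$,
\begin{equation}\label{far}
d_J:=\dist(E,J)>0\quad\text{and}\quad\nu([E-d_J,E+d_J])\ge c_n.
\end{equation}

Suppose $\nu_s$ charges the interior of $I$. Then some $E$ satisfies \eqref{big}, \eqref{far}, and $D(r):=\nu([E-r,E+r])/r\to\infty$ as $r\downarrow0$. Maximizing $D$ over $[1/j,\infty)$, we find arbitrarily small $y$ with $D(r)\le D(y)$ for all $r\ge y$. For such $y$, for $J$ as in \eqref{far}, and with $r=\max(d_J,y)$,
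$$
|\cK(f_n\one_J)(E+iy)|\le\frac{\pi c_n^2}{r}\le\pi c_nD(r)\le\pi c_nD(y)\le2\pi c_n|G_\nu(E+iy)|.
$$
So for large $k$ the left side of \eqref{big} is at most $2\pi\sum_{n\ge k}M_nc_n<\pi$, a contradiction.\qed

\subsection{Piecewise polynomial approximation}
Let $J$ be a compact interval. A continuous real function $f$ belongs to $\cP_J(M,\xi)$ if $J$ can be divided into at most $M$ intervals $J'$, on each of which
$$
\sup_{J'}|f-Q|+\Var(f-Q;J')\le\xi
$$
for some real polynomial $Q$ of degree at most $M$. Such a polynomial has at most $M$ intervals of monotonicity, so $\Var(Q;J')\le2M\sup_{J'}|Q|$. Passing to a common refinement, we obtain
\begin{equation}\label{bern}
\Var(f;J)\le CM^2\big(\sup_J|f|+\xi\big)
\end{equation}
whenever $f$ is a linear combination of at most six elements of $\cP_J(M,\xi)$ with coefficients in $[-2,2]$.

The next lemma involves neither dynamics nor positivity.

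\begin{Lemma}\label{spline}
Let $I$ be a compact interval, $C_1>0$, and let $D$ be a large integer, depending on $I$ and $C_1$. Let $m\le D$, and let $v_1,\dots,v_m:\T\to\R$ extend holomorphically to $|\Im t|\le1/D$ with $|v_j|\le C_1$ there. Then
$$
f(E)=\int_\T\ln\|S(E-v_m(t))\cdots S(E-v_1(t))\|\,dt
$$
belongs to $\cP_I(D^{11},e^{-D})$.
\end{Lemma}
\begin{proof}
Constants here depend on $I$ and $C_1$. The squared norm of a matrix in ${\rm SL}(2,\R)$ is at least $2$. So for bounded real $w_j$, the first and second derivatives of $\ln\|S(w_m)\cdots S(w_1)\|$ are at most $e^{CD}$. In particular $|f'|\le e^{CD}$. Truncating the Fourier series of each $v_j$ at order $D^3$ changes $f$ by at most $e^{-D^2}$ in $C^1(I)$. It therefore suffices to treat real trigonometric polynomials $v_j$ of degree at most $D^3$, bounded by $C_1+1$ on $\T$, and to reach accuracy $\frac12e^{-D}$.

The sum of the squares of the four entries of the product is now a polynomial in $E$ and $w^{\pm1}$, where $w=e^{2\pi it}$. Multiplying by a power of $w$, we get a polynomial $Q(w,E)$ of degree at most $5D^4$, not divisible by $w$. For real $E$,
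$$
|Q(w,E)|\ge2\ \text{ if }|w|=1,\qquad 2f(E)=\int_\T\ln|Q(e^{2\pi it},E)|\,dt.
$$
Let $Z\subset\C$ be the set of zeros of three nonzero polynomials in $E$: the leading coefficient $c(E)$ of $Q$ in $w$, its constant coefficient, and the discriminant in $w$ of the square-free part of $Q$. (The last is omitted if $Q$ does not depend on $w$.) Then $\#Z\le CD^8$.

Let $E_0\in I$ and $r=\min(1,\dist(E_0,\Re Z))>0$. On the disc $|E-E_0|<r$ we have $Q=c(E)\prod_i(w-w_i(E))$, with $c$ and the $w_i$ holomorphic and zero-free. Thus
$$
\varphi(E)=\ln|c(E)|+\sum_{i:\,|w_i(E_0)|>1}\ln|w_i(E)|
$$
is harmonic on the disc. For real $E$ no root meets the unit circle, so Jensen's formula gives $\varphi(E)=2f(E)\ge0$. For complex $E$ it gives
$$
\varphi(E)\le\ln|c(E)|+\sum_i\ln^+|w_i(E)|=\int_\T\ln|Q(e^{2\pi it},E)|\,dt\le CD.
$$
By Harnack's inequality, $|\varphi|\le CD$ for $|E-E_0|\le r/2$. Hence the $k$-th Taylor coefficient of $f$ at $E_0$ is at most $CD(2/r)^k$. On $[E_0-r/8,E_0+r/8]$, the Taylor polynomial of degree $D$ therefore approximates $f$ within $CD4^{-D}$, both uniformly and in variation.

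Outside the $e^{-D^2}$-neighborhood of $\Re Z$, the interval $I$ is covered by $CD^2(\#Z+1)\le CD^{10}$ intervals of this type. On each component of that neighborhood we approximate $f$ by a constant, using $|f'|\le e^{CD}$.
\end{proof}

In particular, for large $n$,
\begin{equation}\label{class}
L_{m_n},\,L_{2m_n}\in\cP_I\big((2m_n)^{11},e^{-2m_n}\big).
\end{equation}

\subsection{Proof of Theorem \ref{approx}}
The bound \eqref{var} follows from \eqref{rate}, \eqref{bern} and \eqref{class}. Estimates like \eqref{rate} go back to \cite{gs1,bj}. We prove it by finding a horizontal line that contains no exceptional phase.

Fix $E\in I$, and write $q=q_n$, $m=m_n$, $\rho=e^{-2aq}$. For $l\in\{m,2m\}$ put
$$
u_l(x)=\ln\|A_l(x,E)\|,\qquad g_l(x)=\tr\big(A_l(x,E)^TA_l(x,E)\big).
$$
The function $g_l$ is holomorphic, $|g_l|\le e^{2u_l}\le e^{Cl}$ for $|\Im x|\le h$, and $g_l=e^{2u_l}\ge2$ on $\R$. Apply Jensen's formula and the Borel--Carath\'eodory inequality on discs of radius $h$ with real centers. They show that $g_l$ has at most $Cl$ zeros $\zeta\in\C/\Z$ with $|\Im\zeta|\le h/2$, counted with multiplicity, and that
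$$
|g_l'(x)/g_l(x)|\le Cl+\sum_\zeta\dist(x,\zeta)^{-1}\qquad(|\Im x|\le h/4).
$$
Choose $\epsilon\in[0,Cm\rho]$ such that the line $\Im x=\epsilon$ is at distance at least $\rho$ from the zeros of $g_m$ and $g_{2m}$. The variation of $\ln|g_l|$ over a period of this line is at most $Cl\ln(1/\rho)\le Claq$. Its mean is at least $2lL_l(E)\ge2lL(E)$, because $\int\ln|g_l(x+i\epsilon)|dx$ is even and convex in $\epsilon$.

We also have $|u_l(x+\alpha)-u_l(x)|\le C$ and $q\le al$. By the Denjoy--Koksma inequality, for \emph{every} $x\in\T$,
$$
u_l(x+i\epsilon)\ge\frac1{2q}\sum_{j=0}^{q-1}\ln|g_l(x+j\alpha+i\epsilon)|-Cq\ge l(L(E)-Ca)\ge0.9\,lL(E),
$$
provided $C_0$ is large. By Lemma \ref{upper}, $u_m(x+i\epsilon)\le1.1\,mL(E)$ for large $n$.

Apply Lemma \ref{AP} with $\Lambda=mL(E)$ and $B_j=A_m(x+(j-1)m\alpha+i\epsilon,E)$. Integrate in $x$, divide by $km$, and let $k\to\infty$. This gives
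$$
|L(E,\epsilon)+L_m(E,\epsilon)-2L_{2m}(E,\epsilon)|\le Ce^{-\gamma m}.
$$
By the Lipschitz bound in $\epsilon$, we get $|L(E)-F_n(E)|\le Ce^{-\gamma m}+Cm\rho\le e^{-aq}$ for large $n$, uniformly in $E\in I$.\qed

\section{Proof for the Liouville scales}\label{sliou}
In this section we prove Theorem \ref{liou}, and constants may also depend on $I$ and $\alpha$. Choose $r_0\in(0,1)$ such that $L\ge\gamma/2$ on $I_2$, where $I_j$ is the closed $jr_0$-neighborhood of $I$. Write
$$
p/q=p_n/q_n,\qquad q'=q_{n+1},\qquad\delta=\alpha-p/q,\qquad\eta=e^{-\kappa q}.
$$
The hypothesis of the theorem gives
\begin{equation}\label{delta}
|\delta|\le1/q'\le\eta^{44}.
\end{equation}
Throughout, $q$ is large, so that $\eta$ is smaller than any fixed power of $1/q$.

\subsection{The periodic approximant}
Let $P_x$ be the operator \eqref{sch} with $p/q$ in place of $\alpha$, and $\Sigma_x$ its spectrum. Let $P_x'$ be multiplication by the sequence $(V'(x+kp/q))_{k\in\Z}$. Let $t(x,z)$ be the trace of the transfer matrix of $P_x$ over one period. It is $1/q$-periodic in $x$.

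By Floquet theory, $P_x$ is the direct integral over $\theta\in(-\pi,\pi)$ of Hermitian $q\times q$ matrices $P(x,\theta)$, with
$$
\det(z-P(x,\theta))=t(x,z)-2\cos\theta,\qquad\|\partial_\theta P(x,\theta)\|\le1.
$$
The fiber of $P'_x$ is $\partial_xP(x,\theta)$. The eigenvalues $\lambda_1(x,\theta)\le\dots\le\lambda_q(x,\theta)$ are $C$-Lipschitz in $x$. For $0<|\theta|<\pi$ they are simple, and hence analytic. As $\theta$ runs over $[-\pi,\pi]$, $\lambda_j(x,\theta)$ sweeps out the $j$-th band of $\Sigma_x=\{E:|t(x,E)|\le2\}$. We put $\lambda_j(x)=\lambda_j(x,\pi/2)$. These are the roots of $t(x,\cdot)$.

The next proof uses the observation from \cite{avila} that $t$ essentially has bounded degree in $e^{2\pi iqx}$.

\begin{Lemma}\label{wegner}
There is $b>0$ such that for each fixed $\sigma\in(0,\gamma/2]$, all large $q$ and all $E\in I_2$,
$$
\big|\{x\in\T:\dist(E,\Sigma_x)\le e^{-\sigma q}\}\big|\le e^{-b\sigma q}.
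$$
\end{Lemma}
\begin{proof}
The Fourier coefficient of $t(\cdot,E)$ of index $kq$ is at most $e^{Cq-2\pi h|k|q}$. So $|t(x,E)-t_0(qx)|\le1$ on $\T$, for a trigonometric polynomial $t_0$ of degree at most $k_0=k_0(V)$, with $k_0\ge1$. The Lyapunov exponent at frequency $p/q$ is at most $q^{-1}\ln(1+\sup_x|t(x,E)|)$. Hence Theorem \ref{cont} gives $\|t_0\|_\infty\ge e^{q(L(E)-o(1))}$.

Lemma \ref{upper} and Cauchy's estimate give $|\partial_zt(x,z)|\le e^{q(L(E)+o(1))}$ for $|z-E|\le e^{-\sigma q}$. Both bounds are uniform in $E\in I_2$. Thus on the set in question,
$$
|t_0(qx)|\le3+e^{q(L(E)-\sigma+o(1))}\le e^{-\sigma q/2}\|t_0\|_\infty.
$$
By the Remez inequality, this set has measure at most $Ce^{-\sigma q/(4k_0)}$. Take $b=1/(5k_0)$.
\end{proof}

From now on $\kappa\le\min(a/2000,\,b\gamma/60)$. The length of the intersection of the $j$-th band with $I_2$ is a $C$-Lipschitz function of $x$. By Lemma \ref{wegner} and Fubini's theorem its integral is at most $Ce^{-b\gamma q/2}$, so its maximum is at most $Ce^{-b\gamma q/4}$. Therefore, for every $x$,
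\begin{equation}\label{thin}
\text{each band of $\Sigma_x$ that meets $I_1$ has length at most $\eta^{14}$.}
\end{equation}

\subsection{The exceptional energies}

\begin{Lemma}\label{bad}
There is a union $\cB\subset I$ of at most $Cq^3$ closed intervals, with $\nu(\cB)\le1/(2q)$, having the following property. If $E\in I\setminus\cB$ and $|\lambda_j(x)-E|\le\eta$, then
\begin{equation}\label{good}
|\lambda_j'(x)|>\eta,\qquad\text{and}\qquad|\lambda_k''(y)|\le C\eta^{-2}\ \text{ for all $k$ and }|y-x|\le\eta/2.
\end{equation}
\end{Lemma}
\begin{proof}
For $|\Im x|\le h$, the roots $\lambda_j(x)$ of $t(x,\cdot)$ are the eigenvalues of $P(x,\pi/2)$, so they are bounded by $C$. Choose $v\in[\eta,2\eta]$ at distance at least $\eta/(4q)$ from all the numbers $|\lambda_j'(0)|$. Define
$$
R_1(x)=\prod_j\partial_zt(x,\lambda_j(x)),\qquad R_2(x)=\prod_j\big((\partial_xt)^2-v^2(\partial_zt)^2\big)(x,\lambda_j(x)).
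$$
These are symmetric in the roots. Hence they are holomorphic for $|\Im x|\le h$, where they are bounded by $e^{Cq^2}$.

For real $x$, differentiating $t(x,\lambda_j(x,\theta))=2\cos\theta$ at $\theta=\pi/2$ gives $|\partial_zt(x,\lambda_j(x))|\ge2$. So $|R_1(0)|\ge1$. On $\R$ we have $R_2=R_1^2\prod_j((\lambda_j')^2-v^2)$, whence $|R_2(0)|\ge(\eta^2/4q)^q\ge e^{-Cq^2}$. By Jensen's formula, $R_1$ and $R_2$ have at most $Cq^2$ zeros modulo $1$ in $|\Im x|\le h/2$.

Let $Z\subset\T$ be the set of real parts of these zeros of $R_1$. If $\dist(x,Z)>\eta$, all the $\lambda_k$ are holomorphic and bounded in the disc of radius $\eta$ about $x$, and Cauchy's estimate gives the second bound in \eqref{good}. Let $\cB$ be the intersection of $I$ with the closed $\eta$-neighborhood of
$$
\bigcup_j\lambda_j\big(\{x\in\T:\dist(x,Z)\le\eta\ \text{ or }\ |\lambda_j'(x)|\le v\}\big).
$$
Then \eqref{good} holds. Each set $\{|\lambda_j'|\le v\}$ has at most $Cq^2$ components, since its boundary points are zeros of $R_2$. So $\cB$ is a union of at most $Cq^3$ closed intervals of length at most $C\eta$.

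Let $J$ be one of these intervals and $E\in J$. Suppose $\dist(E,\Sigma_x)>\eta^{1/2}$, and put $f=(P_x-E)^{-1}e_0$. Then $\|f\|\le\eta^{-1/2}$. Since the commutator of $P_x$ with the position operator has norm at most $2$, also $\|(kf_k)_k\|\le2\eta^{-1}$. From $e_0=(H_x-E)f+(P_x-H_x)f$ we get
$$
\|\one_J(H_x)e_0\|\le C\eta^{1/2}+C|\delta|\eta^{-1}\le C\eta^{1/2}.
$$
By Lemma \ref{wegner} with $\sigma=\kappa/2$, the remaining $x$ have measure at most $\eta^{b/2}$. Hence $\nu(\cB)\le Cq^3(\eta+\eta^{b/2})\le1/(2q)$.
\end{proof}

\subsection{A positivity estimate}
Many bands may cluster near a given energy, and we have no useful lower bound for their separation. The following estimate of Mourre type does not need one.

\begin{Lemma}\label{mourre}
For $E\in I\setminus\cB$ and $x\in\T$, there is a choice of sign such that for all $\psi\in\ell^2(\Z)$,
\begin{equation}\label{pos}
\pm\langle\psi,P_x'\psi\rangle\ge\frac\eta3\|\psi\|^2-C\eta^{-6}\|\psi\|\,\|(P_x-E)\psi\|.
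\end{equation}
\end{Lemma}
\begin{proof}
Let $\cM=\{j:|\lambda_j(x)-E|\le\eta^6\}$. If $\cM$ is empty, then $\dist(E,\Sigma_x)\ge\eta^6/2$ by \eqref{thin}, and \eqref{pos} is trivial. So assume $\cM\ne\emptyset$. Then \eqref{good} applies to each $j\in\cM$.

\emph{Step 1: the sign.} For $j<k$ in $\cM$, the function $\lambda_k-\lambda_j$ is at most $2\eta^6$ at $x$, and is positive at $x\pm\eta^4$. Taylor's formula and \eqref{good} give $|\lambda_k'(x)-\lambda_j'(x)|\le C\eta^2$. So the numbers $\lambda_j'(x)$, $j\in\cM$, have a common sign. We treat the case $\lambda_j'(x)>\eta$; the other is symmetric.

\emph{Step 2: off-diagonal terms.} By \eqref{thin}, there are $E_\pm$ with $r_0/2\le\pm(E_\pm-E)\le r_0$ and $\dist(E_\pm,\Sigma_x)\ge c/q$. Let $\cW\supset\cM$ be the set of indices of the bands lying in $(E_-,E_+)$. Put $s=\eta^8$. For $|y-x|\le2s$, these bands of $\Sigma_y$ stay in $I_1$, at distance at least $c/q$ from the other bands.

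Fix $\theta$ with $0<|\theta|<\pi$. Write $\mu_j(y)=\lambda_j(y,\theta)$, and let $d_{jk}(y)$ be the matrix elements of $\partial_yP(y,\theta)$ in an orthonormal eigenbasis of $P(y,\theta)$. Thus $d_{jj}=\mu_j'$. By \eqref{thin},
\begin{equation}\label{close}
|\mu_j(y)-\lambda_j(y)|\le\eta^{14}\qquad(j\in\cW,\ |y-x|\le2s).
\end{equation}
In the same range, second order perturbation theory gives
$$
\mu_j''=2\sum_{k\in\cW\setminus\{j\}}\frac{|d_{jk}|^2}{\mu_j-\mu_k}+O(q).
$$
Consequently, with $\Gamma=\sum_{j<k,\ j,k\in\cW}|d_{jk}|^2/(\mu_k-\mu_j)\ge0$,
\begin{equation}\label{sum}
2\Gamma\le\sum_{j\in\cW}j\mu_j''+Cq^3,\qquad|\mu_j''|\le2\Gamma+Cq\quad(j\in\cW).
\end{equation}
By \eqref{good} and \eqref{close},
$$
\Big|\int(2s-|y-x|)_+\,\mu_j''(y)\,dy\Big|=|\mu_j(x+2s)-2\mu_j(x)+\mu_j(x-2s)|\le C\eta^{14}.
$$
Integrating the first inequality in \eqref{sum} against the same weight, we obtain
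\begin{equation}\label{Gam}
\int_{x-s}^{x+s}\Gamma(y)\,dy\le Cq^2\eta^6.
\end{equation}
Choose $y_0\in[x-s,x+s]$, depending on $\theta$, with $\Gamma(y_0)\le Cq^2\eta^{-2}$. For $j,k\in\cM$ we have $|\mu_k(y_0)-\mu_j(y_0)|\le3\eta^6$. Hence
\begin{equation}\label{off}
\sum_{j\ne k,\ j,k\in\cM}|d_{jk}(y_0)|^2\le Cq^2\eta^4.
\end{equation}

\emph{Step 3: diagonal terms.} Let $j\in\cM$. By \eqref{sum} and \eqref{Gam}, $\mu_j'$ oscillates by at most $Cq^2\eta^6$ on $[x-s,x+s]$. By \eqref{good} and \eqref{close}, its mean there is $\lambda_j'(x)+O(\eta^6)$. So $d_{jj}(y_0)\ge\eta-Cq^2\eta^6$.

\emph{Step 4: conclusion.} Let $\Pi$ be the spectral projection of $P(y_0,\theta)$ corresponding to the indices in $\cM$. By Step 3 and \eqref{off}, $\Pi\,\partial_yP(y_0,\theta)\,\Pi\ge\frac\eta2\Pi$. By \eqref{thin}, $|\mu_k(y_0)-E|\ge\eta^6/2$ for $k\notin\cM$. Thus for $\phi\in\C^q$,
\begin{gather*}
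\|(1-\Pi)\phi\|\le2\eta^{-6}\|(P(x,\theta)-E)\phi\|+C\eta^2\|\phi\|,\\
\langle\phi,\partial_xP(x,\theta)\phi\rangle\ge(\eta/2-Cs)\|\phi\|^2-C\|\phi\|\,\|(1-\Pi)\phi\|.
\end{gather*}
This is \eqref{pos} in the fiber over $\theta$, with sign and constants independent of $\theta$. Integrate in $\theta$ and use the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Uniform hyperbolicity close to the real axis}

\begin{Lemma}\label{UH}
Let $E\in I\setminus\cB$, $e^{-\sqrt{q'}}\le\epsilon\le\eta^{11}$, and $|z-E|\le\eta^2\epsilon$. Then the cocycle with parameters $(z,\epsilon)$ is uniformly hyperbolic.
\end{Lemma}
\begin{proof}
Otherwise $H_{x+i\epsilon}u=zu$ for some $x\in\R$ and some $u$ with $\sup_k|u_k|=1$. After a shift we may assume $|u_0|\ge1/2$. We first show that $u$ is very small somewhere on each side of the origin.

Let $Y$ be an interval of length $\eta^8$. If $|\lambda_j-E|\le\eta^{10}$ somewhere on $Y$, then $|\lambda_j-E|\le\eta$ on all of $Y$, so $|\lambda_j'|>\eta$ on $Y$. Hence the set of $y\in Y$ with $\min_j|\lambda_j(y)-E|\le\eta^{10}$ has measure at most $2q\eta^9<|Y|$. Using \eqref{thin}, we find $y_\pm$ with
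$$
\eta^8\le|y_\pm-x|\le2\eta^8,\qquad\pm(y_\pm-x)/\delta>0,\qquad\dist(E,\Sigma_{y_\pm})\ge\eta^{10}/2.
$$

Let $k_\pm$ be an integer nearest to $(y_\pm-x)/\delta$, so that $k_-<0<k_+$. Let $R=\lfloor\eta^{11}/|\delta|\rfloor$. Since $x+k\alpha=(x+k\delta)+kp/q$, on the window $|k-k_\pm|\le R$ the sequence $u$ solves $(P_{y_\pm}+U-E)u=0$. Here $U$ is a complex potential with $\|U\|_\infty\le C\eta^{11}$, which we extend by zero.

Conjugation by an exponential weight of rate $c\eta^{10}$ changes $P_{y_\pm}+U$ by at most $\eta^{10}/8$ in norm, if $c$ is small. This gives the Combes--Thomas bound
$$
|(P_{y_\pm}+U-E)^{-1}(k,l)|\le C\eta^{-10}e^{-c\eta^{10}|k-l|}.
$$
The restriction of $u$ to the window solves the equation except at four sites at the ends, where the errors are at most $1$. By \eqref{delta}, $\eta^{10}R\ge\frac12\eta^{21}q'\ge\frac12\eta^{-1}\sqrt{q'}$. Therefore
$$
|u_k|\le C\eta^{-10}e^{-c\eta^{10}R}\le e^{-2\sqrt{q'}}\qquad(|k-k_\pm|\le1).
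$$

Put $\psi=u\one_{[k_-,k_+]}$. Then $\|\psi\|\ge1/2$ and
\begin{equation}\label{quasi}
\|(H_{x+i\epsilon}-z)\psi\|\le4e^{-2\sqrt{q'}}\|\psi\|.
\end{equation}
On the support of $\psi$ we have $|k\delta|\le3\eta^8$. Thus $\|(P_x-E)\psi\|\le C\eta^8\|\psi\|$, and Lemma \ref{mourre} gives $|\langle\psi,P_x'\psi\rangle|\ge\frac\eta4\|\psi\|^2$. Since $V$ is real on $\R$, on the same set
$$
\Im\big(V(x+k\alpha+i\epsilon)-z\big)=\epsilon\big(V'(x+kp/q)+O(\eta^2)\big).
$$
Hence $|\Im\langle\psi,(H_{x+i\epsilon}-z)\psi\rangle|\ge\frac15\epsilon\eta\|\psi\|^2$. Comparing with \eqref{quasi}, we get $\epsilon\le20\eta^{-1}e^{-2\sqrt{q'}}<e^{-\sqrt{q'}}$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{liou}}
Take $\cB_n=\cB$, and put
$$
\Phi(z)=2L(z,\eta^{11}/2)-L(z,\eta^{11}).
$$
Let $E\in I\setminus\cB$. By Lemma \ref{UH}, $L(E,\cdot)$ agrees on $[e^{-\sqrt{q'}},\eta^{11}]$ with an affine function, whose value at $0$ is $\Phi(E)$. The Lipschitz bound in $\epsilon$ gives
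\begin{equation}\label{Phi}
|L(E)-\Phi(E)|\le Ce^{-\sqrt{q'}}.
\end{equation}

By the same lemma, $\Phi$ is harmonic and bounded by $C$ in the disc of radius $\eta^{13}/2$ about $E$. Let $J\subset I\setminus\cB$ be a compact interval. Taylor expansion on subintervals of length $\eta^{13}/4$ shows that $\Phi\in\cP_J(C\eta^{-13}+k,e^{-k})$ for every integer $k\ge C$. Use this with $k=q$ and with $k=q'$, together with \eqref{rate}, \eqref{bern}, \eqref{class} and \eqref{Phi}. We obtain
$$
\Var(F_n-\Phi;J)\le C\eta^{-26}e^{-aq},\qquad\Var(F_{n+1}-\Phi;J)\le C(q')^{22}e^{-\sqrt{q'}}.
$$
Both bounds are at most $e^{-aq/2}$. Since $I\setminus\cB$ has at most $Cq^3$ components,
$$
\Var(F_{n+1}-F_n;I\setminus\cB)\le Cq^3e^{-aq/2}\le1/(2q).
$$
With Lemma \ref{bad}, this proves the theorem.\qed

\section{Proof of Theorems \ref{full} and \ref{lyap}(2)}

\subsection{Proof of Theorem \ref{full}}
We use two known results, both valid for all $\alpha\in\R\setminus\Q$ and $V\in C^\omega(\T,\R)$.

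\begin{Theorem}[Avila \cite{avila1,avila2}]\label{subc}
The restriction of $\nu$ to the subcritical energies is absolutely continuous.
\end{Theorem}

The passage from almost reducibility to this statement is also explained in \cite[Section 4]{gjz}.

\begin{Theorem}[Avila--Fayad--Krikorian \cite{afk}]\label{rot}
For Lebesgue almost every $E$ with $L(E)=0$, the Schr\"odinger cocycle is analytically conjugate to a cocycle of rotations.
\end{Theorem}

A Schr\"odinger cocycle is homotopic to a constant. So the rotation angle in Theorem \ref{rot} is a periodic real analytic function $\vartheta$, and $L(E,\epsilon)=|\Im\int_\T\vartheta(x+i\epsilon)dx|=0$ for small $\epsilon$. Hence the critical energies form a Lebesgue null set. By Theorems \ref{main} and \ref{subc}, $\nu$ is absolutely continuous on its complement.\qed

\subsection{Proof of Theorem \ref{lyap}(2)}
We exploit the discontinuity of $L$ at rational frequencies, which is known to destroy H\"older continuity for generic $\alpha$ \cite{aj}. Write $L^\alpha$ to display the frequency. For irrational $\alpha$, $L^\alpha=\ln\lambda$ on the spectrum \cite{bj}.

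Fix a reduced fraction $p/q$. Chambers' formula says that $t(x,E)=\Delta(E)-2\lambda^q\cos2\pi qx$, with $\Delta$ a monic polynomial. The function $\ell(w)=\int_\T\ln|w-2\cos2\pi\theta|\,d\theta$ vanishes on $[-2,2]$ and is positive elsewhere. By Fubini's theorem,
$$
qL^{p/q}(E)=\int_\T\ell(t(x,E))\,dx=q\ln\lambda+\int_\T\ell\big(\lambda^{-q}(\Delta(E)-2\cos2\pi\theta)\big)\,d\theta.
$$
Let $J$ be a nondegenerate compact interval on which $|\Delta-2\lambda^q|\le1$. Then $J$ lies in the spectrum of the periodic operator with phase $0$. Also $L^{p/q}\ge\ln\lambda+2c$ on $J$, for some $c>0$ depending on $p/q$.

Fix $k$ disjoint open subintervals of $J$. As $\alpha\to p/q$, the operators converge strongly and the density of states measures converge weakly. By the Thouless formula, the mean of $L^\alpha$ over each subinterval converges to that of $L^{p/q}$. So for irrational $\alpha$ near $p/q$, each subinterval contains a point of the spectrum and a point where $L^\alpha>\ln\lambda+c$. Thus $\Var(L^\alpha;J)\ge kc$, and $k$ was arbitrary.

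It follows that for every $M$, the set of irrational $\alpha$ with $\Var(L^\alpha;[-2\lambda-2,2\lambda+2])>M$ is dense. It is open in $\R\setminus\Q$ by Theorem \ref{cont}. Baire's theorem finishes the proof.\qed

\section{Proof for the higher-dimensional case}
Let $Tx=Ux+\alpha$ be an ergodic map of $\T^d$, with $U$ a unipotent integer matrix, and let $V\in C^\omega(\T^d,\R)$. Define $A_m$, $L_m$, $L$ and $N$ using the potential $V(T^nx)$.

\begin{Theorem}\label{ldt}
Let $I$ be a compact interval on which $L\ge\gamma>0$. Suppose there is $\sigma\in(0,1)$ such that, for all large $m=2^k$ and all $E\in I$,
\begin{equation}\label{LDT}
\big|\{x\in\T^d:|m^{-1}\ln\|A_m(x,E)\|-L(E)|>L(E)/10\}\big|\le e^{-m^\sigma}.
\end{equation}
Then $L$ and $N$ are absolutely continuous in the interior of $I$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{multi}]
In both cases it is known that $L$ is continuous, and that for some $\sigma>0$ and all large $m$,
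$$
\big|\{x:|m^{-1}\ln\|A_m(x,E)\|-L_m(E)|>m^{-\sigma}\}\big|\le e^{-m^\sigma},
$$
locally uniformly in $E$. See \cite{bg,gs1,B} for case (1). For case (2) see \cite{bgs}, where it is also shown that $L>0$ everywhere. By Dini's theorem, $L_{2^k}\downarrow L$ locally uniformly. So \eqref{LDT} holds on each compact interval in $\{L>0\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ldt}]
Constants may now depend on all the data. Let $m=2^k$ be large. Put $u_m(x)=\ln\|A_m(x,E)\|$, $\widetilde F_m=2L_{2m}-L_m$, and
$$
\Theta(x,E)=u_{4m}(x)+\sum_{j=1}^2u_m(T^{jm}x)-\sum_{j=0}^2u_{2m}(T^{jm}x).
$$
Then $|\Theta|\le Cm$ and $\int\Theta\,dx=2m(\widetilde F_{2m}-\widetilde F_m)$. Let $X_E=\{x:|\Theta(x,E)|\ge e^{-\gamma m/2}\}$. By \eqref{LDT} and Lemma \ref{AP} for four factors, $|X_E|\le7e^{-m^\sigma}$ for all $E\in I$. To use Lemma \ref{spline}, we write Lebesgue measure as an average over curves, most of which spend little time in $X_E$ for all $E$ at once.

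For fixed $x$, $e^{2\Theta}$ is a rational function of $E$ of degree at most $12m$. So $\mathcal E_x=\{E\in I:x\in X_E\}$ is a union of at most $Cm$ closed intervals. Consider the compact set $W=\bigcup_{E\in I}X_E\times X_E$. If $(x,x')\in W$, then one of $\mathcal E_x,\mathcal E_{x'}$ contains the left endpoint of a component of the other. By Fubini's theorem, $|W|\le Cme^{-m^\sigma}$.

For $(x,v)\in\T^d\times[0,1]^d$, let
$$
\chi_{x,v}(t)=x+v\cos2\pi t,\qquad w(x,v)=\big|\{(t,t')\in\T^2:(\chi_{x,v}(t),\chi_{x,v}(t'))\in W\}\big|.
$$
If $|\cos2\pi t-\cos2\pi t'|\ge\xi$, the distribution of the pair $(\chi_{x,v}(t),\chi_{x,v}(t'))$ has density at most $(2/\xi)^d$ on $\T^{2d}$. The other pairs $(t,t')$ have measure at most $C\sqrt\xi$. Taking $\xi=e^{-m^\sigma/(2d)}$, we get
$$
\iint w\,dx\,dv\le(2/\xi)^d|W|+C\sqrt\xi\le e^{-cm^\sigma}.
$$

For every $E\in I$ we have $|\{t:\chi_{x,v}(t)\in X_E\}|^2\le w(x,v)$. So $f_{x,v}(E)=\int_\T\Theta(\chi_{x,v}(t),E)\,dt$ satisfies
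$$
\sup_I|f_{x,v}|\le e^{-\gamma m/2}+Cm\sqrt{w(x,v)}.
$$
Let $D=m^{d+1}$. Since $\|U^j\|\le Cm^{d-1}$ for $0\le j<4m$, the functions $t\mapsto V(T^j\chi_{x,v}(t))$ are holomorphic and uniformly bounded for $|\Im t|\le1/D$. By Lemma \ref{spline} and \eqref{bern},
$$
\Var(f_{x,v};I)\le CD^{22}\big(e^{-\gamma m/2}+m\sqrt{w(x,v)}+e^{-D}\big).
$$
The average of $f_{x,v}$ over $(x,v)$ is $\int\Theta\,dx$. Hence
$$
\sup_I|\widetilde F_{2m}-\widetilde F_m|+\Var(\widetilde F_{2m}-\widetilde F_m;I)\le e^{-cm^\sigma}.
$$
Summing over $m=2^k$ shows that $L=\lim\widetilde F_{2^k}$ is continuous and of bounded variation on $I$. Now apply Theorem \ref{crit}(1).
\end{proof}

\end{document}
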